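# Hidden Convexity and Hardness in Exchange Markets without Linear Traders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the computation of competitive equilibria in exchange markets whose traders draw their utility functions from a prescribed family. Chen, Paparas, and Yannakakis asked for a property of the family that separates tractable from intractable markets. They also asked whether the auxiliary linear traders in their general hardness theorem can be removed. We answer both questions in their model. The separating property is a hidden convexity: rescaled excess demand is monotone in the square roots of the prices. If one member of the family lacks this property, computing an approximate equilibrium is PPAD-hard within the family itself, with no linear traders added and no smoothness assumption. Otherwise, an approximate equilibrium can be computed in polynomial time whenever each trader's own problem can be solved in polynomial time. The same square root marks the onset of the Sonnenschein–Mantel–Debreu phenomenon: markets with one common CES exponent approximate every excess demand function if and only if that exponent is below $-1$.

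## 1. Introduction

This work concerns Arrow–Debreu exchange markets, in which traders sell their endowments, buy their preferred bundles, and prices must balance supply and demand. The difficulty of finding such prices depends on the utility functions. Linear utilities admit polynomial-time algorithms (Jain 2007), whereas Leontief and separable piecewise-linear utilities lead to PPAD-hard problems (Codenotti et al. 2006, Chen et al. 2009).

Chen et al. (2017) ask whether a single property of a family $\mathcal U$ of utility functions decides between these outcomes. They prove hardness for families that they call *non-monotone*, but only after $\mathcal U$ is enlarged by all linear utilities. They leave open "whether we can further reduce the gap and whether we can remove the use of linear functions." The enlargement is essential to their reduction. Linear demand jumps at a point of indifference, and these jumps confine prices to the small region where the reduction is valid. A general family has no such jumps, and nothing is known about its demand outside that region. A market built from it might therefore always have an easy equilibrium somewhere else.

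In this paper, we settle both questions. Our starting point is the idea of Chen et al. (2025), who expose the convexity of a queueing control problem by a square-root change of variables. Applied to prices, this change of variables yields an inequality on individual demand, which we call *root monotonicity*, under which market clearing is a monotone equation. Our main result is the converse: a single violation of the inequality makes $\mathcal U$ itself PPAD-hard. Besides the violating function, the reduction uses only the one-good utility that Chen et al. (2017) require every family to contain.

The main new tool is a replacement for linear traders. From an arbitrary violation, we construct a two-good market that has exactly one equilibrium price ratio, at which its excess demand vanishes to order at least three. Uniqueness excludes distant equilibria, and degeneracy supplies the amplification that logical gates need. For CES utilities we prove more: as soon as root monotonicity fails, aggregate excess demand can approximate any function allowed by homogeneity and Walras' law.

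### 1.1. Literature Review

Most positive results rely on gross substitutability (Arrow et al. 1959, Codenotti et al. 2005b) or on convex programs (Jain 2007). The closest is Codenotti et al. (2005a), who use a power transformation of prices to obtain a convex program for CES exponents $-1\le\rho<0$, and treat $\rho>0$ with a different program. Our transformation is related to theirs, but it produces a monotone operator and needs no functional form. The algorithm then follows from the accuracy certificates of Nemirovski et al. (2010).

On the negative side, confining prices with linear demand goes back to Chen et al. (2009). Chen et al. (2017) combine this device with non-monotone submarkets that cancel first-order price effects, and we borrow the cancellation idea. For CES utilities with $\rho<-1$, they avoid linear traders by working with the explicit demand formula. Rubinstein (2018) and Deligkas et al. (2026) strengthen the inapproximability of known hard classes. Duan and Mehlhorn (2015) also record the exact boundary as an open problem. In a different model, Hajiaghayi and Mahdavi (2026) find a sharp threshold between monotone and PPAD-hard network Cournot games. Our reduction starts from the Pure-Circuit problem of Deligkas et al. (2024), and it smooths demand by mixing over units of measurement, as in Grandmont (1992).

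Our paper is also related to the theorems of Sonnenschein (1973), Mantel (1974), and Debreu (1974), according to which aggregate excess demand is essentially arbitrary. Mantel (1976) shows that homothetic preferences suffice. These results tailor the preferences to the target function. They do not cover quantitative restrictions on utilities, as Toda and Walsh (2024) point out. We are not aware of an earlier version for a fixed CES exponent.

## 2. Problem Setting

We use the model of Chen et al. (2017). Let $\mathcal U$ be a countable family of functions $u:\mathbb R_+^k\to\mathbb R$, each named by a binary string, where $k$ may depend on $u$. A *market over $\mathcal U$* has $n$ goods and finitely many traders. Each trader has a nonzero rational endowment $w\in\mathbb R_+^n$ and a utility function
$$u(x_{j_1}/\lambda_1,\dots,x_{j_k}/\lambda_k).$$
Here $u\in\mathcal U$, the goods $j_1,\dots,j_k$ that she uses are distinct, and the *units* $\lambda_1,\dots,\lambda_k$ are positive rationals. The total supply $W$ is positive in every coordinate.

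**Assumption 1.** *Both of the following conditions hold:*

1. *Every $u\in\mathcal U$ is continuous, quasi-concave, and locally non-satiated.*
2. *$\mathcal U$ contains a strictly increasing function of one variable.*

These are the standing assumptions of Chen et al. (2017). The second permits traders who want only one good.

Powers, roots, logarithms, and the product $\circ$ of vectors are taken coordinatewise. For prices $p\gg0$ and income $I>0$, let $V(p,I)$ be the maximum of $u$ over $\{x\ge0:p\cdot x\le I\}$, and let $D(p,I)$ be the set of maximizers. The function $V$ is continuous, and $D$ is upper hemicontinuous with compact convex values. Local non-satiation gives
$$u(x)\ge V(p,I)\quad\Longrightarrow\quad p\cdot x\ge I. \tag{1}$$
Let $Z(p)$ be the set of aggregate excess demands at $p$. By (1), $p\cdot z=0$ for all $z\in Z(p)$.

A bundle $x$ is *$\varepsilon$-optimal* at $(p,I)$ if $p\cdot x\le(1+\varepsilon)I$ and $u(x)\ge V(p,(1-\varepsilon)I)$. An *$\varepsilon$-equilibrium* consists of prices $p\gg0$ and, for each trader, an $\varepsilon$-optimal bundle of the goods she uses, such that total demand is at most $(1+\varepsilon)W$. Chen et al. (2017) require exactly optimal bundles, and our hardness result covers their definition as well. For the algorithm only, we need each trader's problem to be tractable.

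**Assumption 2.** *Given $u\in\mathcal U$ and rational $p\gg0$, $I>0$, and $\gamma>0$, a rational $\gamma$-optimal bundle can be computed in time polynomial in the binary length of the input.*

## 3. Monotone Reformulation

Define $s:=\sqrt p$ and $G(s):=s\circ Z(s^2)$. Market clearing becomes $0\in G(s)$. The following condition makes this a monotone equation.

**Definition 1 (Root Monotonicity).** A utility function is *root-monotone* if, for all $x\in D(p,I)$ and $x'\in D(p',I')$,
$$\sqrt{p\circ p'}\cdot(x+x')\ \ge\ 2\sqrt{II'}. \tag{2}$$

**Proposition 1.** *Suppose Assumption 1 holds and every $u\in\mathcal U$ is root-monotone. In every market over $\mathcal U$,*
$$(s-s')\cdot(g-g')\le0\qquad\text{for all } g\in G(s),\ g'\in G(s'). \tag{3}$$

*Proof of Proposition 1.* Write $g=s\circ z$, $g'=s'\circ z'$, and $q=s\circ s'$. Since $s\cdot g=s'\cdot g'=0$, the left side of (3) equals $-q\cdot(z+z')$. Inequality (2) is unchanged by a change of units. Together with the Cauchy–Schwarz inequality, it gives, for each trader,
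$$q\cdot(x+x')\ge2\sqrt{(p\cdot w)(p'\cdot w)}\ge2\,q\cdot w.$$
Summing over traders yields $q\cdot(z+z')\ge0$. ∎

**Theorem 1.** *Suppose Assumptions 1 and 2 hold and every $u\in\mathcal U$ is root-monotone. An $\varepsilon$-equilibrium of any market over $\mathcal U$ can be computed in time polynomial in the size of the market and $\log(1/\varepsilon)$.*

#### Special Case: CES Utilities

Let $u(x)=(\sum_j a_jx_j^\rho)^{1/\rho}$ with $\rho<1$ and $\rho\ne0$, and put $\alpha:=\rho/(\rho-1)$. The budget share of good $j$ is proportional to a constant times $p_j^\alpha$. Let $r_j=p'_j/p_j$, and let $\mathbb E$ denote the average under the budget shares at $p$. With $q=\sqrt{p\circ p'}$,
$$(q\cdot x)(q\cdot x')=II'\,\frac{\mathbb E[r^{1/2}]\ \mathbb E[r^{\alpha-1/2}]}{\mathbb E[r^{\alpha}]}.$$
If $\rho\ge-1$, then $\alpha\le1/2$, and Chebyshev's association inequality shows that the fraction is at least one. Hence (2) holds. If $\rho<-1$, then (2) fails, as Theorem 3 below shows.

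## 4. Markets without Hidden Convexity

### 4.1. Hardness without Linear Traders

We now state the main result.

**Theorem 2.** *Suppose Assumption 1 holds and some $u\in\mathcal U$ is not root-monotone. There is a constant $\varepsilon_0>0$ such that computing an $(\varepsilon_0/n)$-equilibrium of a market over $\mathcal U$ with $n$ goods is PPAD-hard. The hard markets use only $u$ and the one-variable function of Assumption 1.*

The hard markets are strongly connected in the sense of Chen et al. (2017), so they have exact equilibria. Every good is the only good wanted by some trader, so allowing zero prices creates no further solutions.

**Corollary 1.** *Suppose Assumption 1 holds.*

1. *Under Assumption 2, the approximate equilibrium problem over $\mathcal U$ is solvable in polynomial time if every member of $\mathcal U$ is root-monotone, and it is PPAD-hard otherwise.*
2. *Every family that is non-monotone in the sense of Chen et al. (2017) is PPAD-hard without additional linear traders.*

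*Proof of Corollary 1.* Part 1 combines Theorems 1 and 2. A non-monotone family has a market and prices at which $Z_1$ is locally single-valued, with $Z_1\ge0$ and $\partial Z_1/\partial p_1>0$. There, $\partial G_1/\partial s_1=Z_1+2p_1\,\partial Z_1/\partial p_1>0$, which contradicts (3). Hence Theorem 2 applies. ∎

The proof of Theorem 2 proceeds as follows. We smooth the violating trader and arrange copies of her around a ring, which produces an unstable equilibrium. We then remove goods one at a time until two remain. Next, we add just enough one-good traders to make the equilibrium unique, which leaves it degenerate. Networks of the resulting markets solve equations of the form $\xi_v^d=\ell_v(\xi)$, with $d\ge3$ odd and $\ell_v$ affine, and these equations encode circuits.

#### Counterexample: Non-Monotonicity Is Not Necessary

Let $\mathcal U$ consist of the identity function and $u(x)=\min\{\sqrt{x_1x_2},\sqrt{x_3x_4}\}$. The bundle $(1,1,1,1)$ is optimal with income $10$ at both $(1,1,4,4)$ and $(4,4,1,1)$. Inequality (2) would require $16\ge20$, so $\mathcal U$ is PPAD-hard.

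However, $\mathcal U$ is not non-monotone. Fix all prices except $s_1^2$, and consider a trader with income $w_1s_1^2+I_0$. Her contribution to $G_1$ is one of
$$\frac{w_1s_1^2+I_0}{2(s_1+c)}-w_1s_1\ \ (c>0),\qquad \frac{I_0}{s_1},\qquad -w_1s_1.$$
Each is nonincreasing in $s_1$, so $\partial G_1/\partial s_1\le0$ in every market over $\mathcal U$.

### 4.2. A Sonnenschein–Mantel–Debreu Theorem for a Fixed Exponent

**Theorem 3.** *Fix $\rho<-1$ and integers $n\ge2$ and $m\ge0$. Let $z:\mathbb R^n_{++}\to\mathbb R^n$ be of class $C^m$ and homogeneous of degree zero, with $p\cdot z(p)=0$. Then $z$ is a limit of excess demand functions of finite markets in which every trader has a CES utility with exponent $\rho$. The convergence is uniform on compact sets, together with all derivatives up to order $m$. For $-1\le\rho<1$, the statement is false.*

A CES utility describes an expected-utility maximizer with constant relative risk aversion $1-\rho$. Thus, at any common risk aversion above two, differences in beliefs and endowments alone make aggregate excess demand arbitrary up to approximation.

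## 5. Technical Proofs

The first two proofs share a revealed-preference lemma.

**Lemma 1.** *Let $x$ be $\gamma$-optimal at $(p,I)$ with $0\le\gamma<1$. Let $q\gg0$ and $t>0$, and put $\tilde p=p+tq$ and $\tilde I=\tilde p\cdot x$. Every $\tilde x\in D(\tilde p,\tilde I)$ satisfies $q\cdot\tilde x\le q\cdot x+2\gamma I/t$.*

*Proof of Lemma 1.* Since $u(\tilde x)\ge u(x)$, (1) gives $p\cdot\tilde x\ge(1-\gamma)I\ge p\cdot x-2\gamma I$. Subtract this from $\tilde p\cdot\tilde x\le\tilde p\cdot x$. ∎

### 5.1. Proof of Theorem 1

Choose units so that $W=\mathbf 1$, and assume $\varepsilon<1$. Put $\beta=\varepsilon/2$ and $F(s)=\beta(s-\mathbf 1)-G(s)$.

**Step 1: A zero of $F$.** By Kakutani's theorem, the variational inequality for $F$ on $\{s\ge(\beta/4)\mathbf 1,\ \|s\|_2\le2\sqrt n\}$ has a solution $s^*$. Thus some $f\in F(s^*)$ has the form $f=\nu-\kappa s^*$, where $\nu\ge0$ and $\kappa\ge0$ are multipliers of active constraints.

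Excess demand is at least $-1$, so $f_j<0$ whenever $s_j^*=\beta/4$. If $\kappa>0$, it follows that $f\le0$. This contradicts $s^*\cdot f=\beta(\|s^*\|_2^2-\sum_js_j^*)>0$. Hence $\kappa=0$, no lower bound is active, and $f=0$.

The corresponding excess demand is $z_j^*=\beta(1-1/s_j^*)<\beta$. From $z^*_j\ge-1$ and $s^*\cdot f=0$, we obtain $s_j^*\ge\beta/2$ and $\|s^*\|_2\le\sqrt n$. Therefore the box $B=[\beta/4,2n]^n$ contains the ball of radius $\beta/4$ around $s^*$.

**Step 2: Inexact monotonicity.** We write $\Lambda$ for bounds that do not depend on $\gamma$ and whose logarithms are polynomial in the market size and $\log(1/\varepsilon)$. For rational $s\in B$, compute $\gamma$-optimal bundles at $s^2$, and let $f(s)$ be the resulting approximation of $F(s)$. Then $\|f(s)\|_2\le\Lambda$.

For each trader, apply Lemma 1 with $q=s\circ s^*$ and $t=\sqrt\gamma$. Then apply (2) to $\tilde x$ and her bundle $x^*$ at $(s^*)^2$. Since $\tilde p\le(1+\Lambda\sqrt\gamma)p$ and $\tilde I\ge(1-\gamma)I$, this gives $q\cdot(x+x^*)\ge2\sqrt{II^*}-\Lambda\sqrt\gamma$. Walras' law holds at $s^2$ up to $\Lambda\gamma$. The proof of Proposition 1 now yields
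$$f(s)\cdot(s-s^*)\ge\beta\|s-s^*\|_2^2-\Lambda\sqrt\gamma. \tag{4}$$

**Step 3: The algorithm.** Run the ellipsoid method on $B$ (Grötschel et al. 1988), cutting with $f^i=f(s^i)$ at each center $s^i\in B$. After polynomially many steps, either some $f^i=0$, or the set $\{s\in B:f^i\cdot(s^i-s)\ge0\ \forall i\}$ has volume less than $\gamma^n\operatorname{vol}(B)$. In both cases,
$$\max_{s\in B}\min_if^i\cdot(s^i-s)\le\Lambda\gamma,$$
since otherwise that set would contain $(1-\gamma)s+\gamma B$ for a maximizer $s$. Linear programming duality provides computable convex weights $\omega_i$ with
$$\sum_i\omega_if^i\cdot(s^i-s)\le\Lambda\gamma\qquad\text{for all }s\in B.$$
Take $s=s^*$, and then let $s$ range over the ball around $s^*$. By (4),
$$\sum_i\omega_i\|s^i-s^*\|_2^2\le\Lambda\sqrt\gamma,\qquad\Big\|\sum_i\omega_if^i\Big\|_2\le\Lambda\sqrt\gamma.$$

Discard the indices with $\omega_i<\gamma^{1/4}$ and renormalize the weights. The remaining centers are within $\Lambda\gamma^{1/8}$ of $s^*$. Output the square of any one of them, and give each trader the weighted average of her bundles.

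Take $\log(1/\gamma)$ to be a sufficiently large polynomial. Each retained bundle is then $\varepsilon$-optimal at the output prices, and so is their average, by quasi-concavity. The bound on $\sum_i\omega_if^i$ shows that the averaged excess demand is within $\beta$ of $z^*$. It is therefore at most $\varepsilon$ in every coordinate. ∎

### 5.2. Proof of Theorem 2

We track money instead of quantities. The *inflow* of a good is the money spent on it minus the value of its supply. A *field* on a finite set $T$ of goods is a continuous map $Y:\mathbb R^T_{++}\to\mathbb R^T$ that is homogeneous of degree one and satisfies $\sum_gY_g=0$.

Multiplying a trader's endowment and units by a positive rational *weight* multiplies her spending by that weight. We write $a\to b$ for the trader who owns one unit of $a$ and wants only $b$. A *link* is a pair $a\to b$, $b\to a$ with positive weights. With unit weights, its field $L^{ab}$ has inflow $p_b-p_a$ at $a$.

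A *gadget* is a finite set of traders whose goods are divided into *terminals* and *private goods*. Each private good must be joined to a terminal by a path of links. A *state* of a gadget consists of nonnegative prices and a division of each trader's income among the goods she uses, subject to two requirements:

- A trader buys an optimal bundle whenever her income and the prices of her goods are positive.
- Every private good has inflow zero.

In a state, the terminal inflows $y_g$ sum to zero.

**Definition 2.** A field $Y$ on $T$ is *realizable with constant $C$* if, for every $\delta\in(0,1)$, some gadget with terminal set $T$ satisfies, in every state,
$$y_g\ge-Cp_g\quad\text{for all }g\in T, \tag{5}$$
$$\|y-Y(p_T)\|_\infty\le\delta\|p_T\|_\infty\quad\text{whenever }\min_{g\in T}p_g\ge\delta\|p_T\|_\infty>0. \tag{6}$$

The constant $C$ does not depend on $\delta$. Note that (5) implies $y_g\le C\sum_{j\in T\setminus g}p_j$, and that $Y$ inherits both bounds.

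**Lemma 2.** *The following operations preserve realizability.*

1. *Nonnegative linear combinations, with the constants combined in the same way; changes of units $p\mapsto Y(\lambda\circ p)$, with constant $C\|\lambda\|_\infty$; and locally uniform limits of fields with a common constant.*
2. *Merging a good $m$ into a good $0$, that is, setting $p_m=p_0$ and adding the two inflows.*
3. *Eliminating a good $m$, that is, substituting $p_m=\pi(p_{-m})$ in $Y+tL^{m0}$. Here $t>0$ is rational, and we assume that $Y_m+t(p_0-p_m)=0$ has a unique positive solution $\pi(p_{-m})$, which is continuous.*

*Proof of Lemma 2.* For rational coefficients and units, part 1 follows by rescaling traders and taking unions of gadgets with disjoint private goods. The statement about limits is immediate from Definition 2, and it covers real coefficients and units.

For parts 2 and 3, add a link of weight $M$ between $m$ and $0$, and declare $m$ private. In every state, $y_m=M(p_m-p_0)$, so (5) gives
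$$\frac{M}{M+C}\,p_0\le p_m\le p_0+\frac CM\sum_{j\in T\setminus m}p_j. \tag{7}$$
The new inflow at $0$ is $y_0+y_m$. It is at least $-2Cp_0$, because $y_m<0$ implies $p_m<p_0$. Thus (5) holds with constant $2C$.

For part 2, take $M$ large and use (7) and the continuity of $Y$. For part 3, take $M=t$. When $p_{-m}$ lies in a compact set of positive prices, (7) confines $p_m$ to a compact subinterval of $(0,\infty)$. As the accuracy of the original gadget improves, $Y_m+t(p_0-p_m)$ tends to zero uniformly over such states. By compactness and uniqueness, so does $p_m-\pi(p_{-m})$. This proves (6). ∎

**Step 1: A smooth violation.** We first show that $D(p,1)$ is a singleton for almost every $p$; results of this kind go back to Mas-Colell and Neuefeind (1977). For a rational vector $v$ and a positive integer $i$, let $E_{v,i}$ be the closed set of $p\ge\mathbf 1/i$ for which some $x,x'\in D(p,1)$ satisfy $v\cdot x\ge1$ and $v\cdot x'\le-1$. Distinct points of $D(p,1)$ are linearly independent, so these countably many sets cover all exceptional prices.

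Let $p,p'\in E_{v,i}$, labeled so that $V(p',1)\ge V(p,1)$. By (1), $(p-p')\cdot x\ge0$ for all $x\in D(p',1)$, and these bundles satisfy $\|x\|_\infty\le i$. Hence $p-p'$ cannot be a nonzero multiple of $v+e$ with $\|e\|_1<1/i$. Thus $E_{v,i}$ misses an open cone at each of its points. It is null by Lebesgue's density theorem.

Let $\mathcal S(\zeta)=\{e^\zeta\circ x:x\in D(e^\zeta,1)\}$ be the set of budget shares. For a smooth, compactly supported probability density $\chi$ on $\mathbb R^k$, the function $\sigma(\zeta)=\int\mathcal S(\zeta+\theta)\chi(\theta)\,d\theta$ is well defined and smooth. Define a field on $\{0,1,\dots,k\}$ by
$$Y_0=-p_0,\qquad Y_j=p_0\,\sigma_j(\zeta)\quad(j\ge1),\qquad\text{where }\zeta_l=\log(p_l/p_0).$$

This field is realizable with constant $1$. Indeed, a trader who owns $w$ units of good $0$ and applies $u$ with units $we^\theta$ spends a vector in $wp_0\,\mathcal S(\zeta+\theta)$. Approximate $\chi$ weakly by finitely supported probability measures with rational weights $w$ and rational $e^\theta$. The coordinatewise maximum and minimum of $\mathcal S$ are bounded, are respectively upper and lower semicontinuous, and agree almost everywhere. By the portmanteau theorem, the averaged shares converge to $\sigma(\zeta)$ along any sequence $\zeta^i\to\zeta$ and for any choice of optimal bundles. This is the uniform approximation required in (6).

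Now take a violation of (2), and apply Lemma 1 at both points with $\gamma=0$, $q=\sqrt{p\circ p'}$, and $t$ small. We obtain two price–income pairs at which (2) fails for *every* choice of optimal bundles. By upper hemicontinuity, it still fails for the shares $\sigma$ if $\chi$ is concentrated near zero.

Treat the two incomes as prices of good $0$. The violation then says that $\hat G_j(s):=Y_j(s^2)/s_j$ fails (3). Hence $a^\top D\hat G(s)a>0$ for some $s$ and $a$. After a change of units, we may assume $s=\mathbf 1$. Let $A=DY(\mathbf 1)$. Then $D\hat G(\mathbf 1)=2A-\operatorname{diag}Y(\mathbf 1)$, $A\mathbf 1=Y(\mathbf 1)$, and $\mathbf 1^\top A=0$. Therefore,
$$\sum_{j,l}A_{jl}(a_j-a_l)^2=-a^\top D\hat G(\mathbf 1)a<0. \tag{8}$$
By perturbing and scaling $a$, we may take $a_0,\dots,a_k$ to be distinct integers.

**Step 2: An unstable ring.** Take goods $\mathbb Z/Q\mathbb Z$ with $Q$ large. For each good $g$ and each sign, take a copy of $Y$ in which good $j$ is renamed $g\pm a_j$. The sum of these $2Q$ fields vanishes at $\mathbf 1$, because every good receives $2\sum_jY_j(\mathbf 1)=0$. Its Jacobian $J$ at $\mathbf 1$ is symmetric and circulant, and $J\mathbf 1=0$. With $\vartheta=2\pi/Q$, one eigenvalue of $J$ is
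$$2\sum_{j,l}A_{jl}\cos\big(\vartheta(a_j-a_l)\big)=-\vartheta^2\sum_{j,l}A_{jl}(a_j-a_l)^2+O(\vartheta^4),$$
which is positive by (8).

Since $J\mathbf 1=0$, the matrix $-J$ fails to be positive semidefinite even after row and column $0$ are deleted. It therefore has a negative principal minor that avoids good $0$. Merge all goods outside this minor into good $0$. We obtain a realizable $C^1$ field, again denoted by $Y$, on goods $0,1,\dots,m$, with
$$Y(\mathbf 1)=0,\qquad\det\big(-\partial_lY_j(\mathbf 1)\big)_{1\le j,l\le m}<0. \tag{9}$$

**Step 3: Reduction to two goods.** A field on $\{1,0\}$ is determined by its *profile* $\varphi$, defined by $Y_1=p_0\varphi(p_1/p_0)$. A realizable profile satisfies $-Cr\le\varphi(r)\le C$. Put
$$\mu_\varphi(r):=\min\{\varphi'(r),\ r\varphi'(r)-\varphi(r)\}.$$
We claim that some realizable $C^1$ profile has $\mu_\varphi(1)>0$. We use induction on $m$ in (9). Suppose first that
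$$\partial_mY_m(p)>\max\{0,\ Y_m(p)/p_m\}\qquad\text{for some }p. \tag{10}$$
Change units so that $p=\mathbf 1$, and merge all goods other than $m$. The resulting profile proves the claim. When $m=1$, (9) implies (10).

Suppose next that (10) fails, so that $m\ge2$. Choose a rational $t>0$ so small that $Y+tL^{m0}$ still satisfies (9). The function $p_m\mapsto Y_m+t(p_0-p_m)$ is positive near zero and negative near infinity. At each of its zeros, $Y_m/p_m<t$, and hence $\partial_mY_m<t$. Its derivative is thus negative at every zero. The zero is therefore unique, and it is $C^1$ in $p_{-m}$.

Eliminate good $m$ by Lemma 2. The new field vanishes at $\mathbf 1$, and its matrix in (9) is the Schur complement with respect to a positive diagonal entry. Hence (9) holds with $m-1$ in place of $m$. This proves the claim.

**Step 4: A unique and degenerate equilibrium.** The next lemma replaces the linear traders.

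**Lemma 3.** *There is a realizable field $N^{ab}$ on two goods $a,b$ with*
$$N^{ab}_a=(p_a-p_b)-p_b\,h(p_a/p_b),$$
*where $h$ is analytic on $(0,\infty)$ and vanishes only at $1$. Moreover, $h(1+x)=\kappa x^d+O(x^{d+1})$ for a positive integer $\kappa$ and an odd integer $d\ge3$.*

*Proof of Lemma 3.* Replace the profile from Step 3 by $r\mapsto\mathbb E[\varphi(re^{\Theta})]$, where $\Theta$ is a centered Gaussian variable with small variance. Applying Lemma 2 to Riemann sums shows that the new profile is realizable. It still has $\mu_\varphi(1)>0$. In addition, $\varphi(e^\zeta)$ now extends to an entire function that is $O(1+e^{\operatorname{Re}\zeta})$ on the strip $|\operatorname{Im}\zeta|\le1$.

We first arrange that $\mu_\varphi$ attains a positive maximum. By Cauchy's estimate, $t:=\limsup_{r\to\infty}\varphi'(r)$ is finite. There are three cases.

- Suppose $t>0$. Choose $\lambda_i\to\infty$ with $\varphi'(\lambda_i)\to t$. The profiles $\varphi(\lambda_ir)/\lambda_i$ are realizable with a common constant. By Montel's theorem, a subsequence converges, together with its derivatives, to a realizable analytic profile $\tilde\varphi$. It satisfies $\tilde\varphi\le0$, $\tilde\varphi'\le t$, and $\tilde\varphi'(1)=t$. Hence $\mu_{\tilde\varphi}\le t=\mu_{\tilde\varphi}(1)$, and we replace $\varphi$ by $\tilde\varphi$.
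- Suppose $\limsup_{r\to0}(r\varphi'(r)-\varphi(r))>0$. Exchanging the two goods replaces $\varphi(r)$ by $-r\varphi(1/r)$, which falls under the first case.
- Otherwise, $\limsup\mu_\varphi\le0$ at both ends of $(0,\infty)$, so the positive supremum of $\mu_\varphi$ is attained.

Let $r_0$ be a maximizer, and write the tangent line of $\varphi$ at $r_0$ as $c_1r-c_0$. Then $\min\{c_0,c_1\}=\max\mu_\varphi>0$. Define
$$\psi(r)=\varphi(r)+c_0-c_1r.$$
This analytic function is positive near zero and negative near infinity, and $\psi(r_0)=\psi'(r_0)=0$. Moreover,
$$\varphi'=c_1+\psi',\qquad r\varphi'-\varphi=c_0+r\psi'-\psi.$$

As $r$ approaches any zero of $\psi$, analyticity gives $\psi(r)=o(\psi'(r))$. If $\psi'(r)>0$ at a point sufficiently close to that zero, then $\varphi'>c_1$ and $r\varphi'-\varphi>c_0$ there. This contradicts maximality. Hence $\psi$ is strictly decreasing through each of its zeros. It follows that $r_0$ is the only zero, and that its order $d$ is odd and at least three.

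Let $c=\min\{c_0,c_1r_0\}$ and $h(r)=-\psi(r_0r)/c$. Then
$$(p_a-p_b)-p_bh(p_a/p_b)=\frac1c\Big[p_b\,\varphi(r_0p_a/p_b)+(c_0-c)p_b-(c_1r_0-c)p_a\Big].$$
The right side combines a change of units of $\varphi$ with nonnegative multiples of $b\to a$ and $a\to b$, so it is realizable. Finally, for $\lambda\ge1$, replacing $N^{ab}$ by $\lambda N^{ab}+(\lambda-1)L^{ab}$ multiplies $h$ by $\lambda$. We use this to make $\kappa$ an integer. ∎

**Step 5: The market.** A Pure-Circuit instance is a set of nodes, each of which is the output of exactly one gate. The three nodes of a gate are distinct. The task is to assign values in $\{0,1,\bot\}$ to the nodes so that the following rules hold.

- A NOR gate has two inputs and one output. The output is $1$ if both inputs are $0$, and it is $0$ if some input is $1$.
- A PURIFY gate has one input and two outputs. At least one output lies in $\{0,1\}$. If the input lies in $\{0,1\}$, both outputs equal it.

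This problem is PPAD-complete (Deligkas et al. 2024). We may assume that each node is an input of at most one gate. Indeed, a node can be distributed through a tree of PURIFY gates, which copies the values $0$ and $1$.

The *main goods* of our market are a good $0$ and two goods $v,v'$ for each node $v$. To each main good $g\ne0$ we assign an affine form $\ell_g$:

- For every node $v$, set $\ell_v=\xi_{v'}$.
- For a NOR gate with inputs $a,b$ and output $v$, set $\ell_{v'}=-\xi_a-\xi_b-1$.
- For a PURIFY gate with input $a$ and outputs $v,w$, set $\ell_{v'}=2\xi_a+1$ and $\ell_{w'}=2\xi_a-1$.

Let $C\ge1$ be a constant for the field $N$ of Lemma 3. Fix a small rational $\tau>0$, and put $\eta=\kappa\tau^{d-1}$ and $\delta=\tau^{d+1}$. Let $\Gamma$ be a gadget that realizes $N$ with accuracy $\delta$. Each occurrence of $N$ below is implemented by a copy of $\Gamma$ with its own private goods.

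For each main good $g\ne0$, include $N^{g0}+L^{g0}$, whose inflow at $g$ is $-p_0h(p_g/p_0)$. Write $\ell_g$ as a sum of at most three terms $\pm\xi_a$ and $\pm1$. For each term, include the following components, with all weights multiplied by $\eta$.

| Term | Components | Inflow at $g$ |
|---|---|---|
| $+\xi_a$ | $0\to a,\ a\to g,\ g\to0,\ N^{a0},\ N^{g0}$ | $p_a-p_0$ |
| $-\xi_a$ | $0\to g,\ g\to a,\ a\to0,\ N^{ag}$ | $p_0-p_a$ |
| $+1$ | $0\to g$ with weight $\tau$ | $\tau p_0$ |
| $-1$ | $g\to0$ with weight $\tau$ | $-\tau p_g$ |

The last column omits the terms involving $h$. With the same omission, the inflow at $a$ is zero in the first two rows. Each main good other than $0$ belongs to at most $\Delta$ components from the table, where $\Delta$ is an absolute constant.

The number $\tau$ and the gadget $\Gamma$ depend only on $u$. Hence the market can be built in polynomial time, and $\|W\|_1=O(n)$. All goods are connected by links.

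**Step 6: Confinement of prices.** We first extend (5) and (6) to approximate states. Consider a state of $\Gamma$ in which both terminal prices are zero. No money leaves the terminals, so none enters them. A private good with a positive price would send money along its path of links and eventually into a terminal. Hence all prices are zero. The states form a closed cone, so there is $K_\Gamma\ge1$ such that private prices are at most $K_\Gamma\max\{p_a,p_b\}$ in every state.

Now let the prices of $\Gamma$ lie in $(0,1]$, let its traders hold $\gamma$-optimal bundles, and let its private inflows be at most $\gamma$ in absolute value. As $\gamma\to0$, every limit point of such configurations is a state. Therefore, with $o(1)$ uniform as $\gamma\to0$:

- Private prices are at most $K_\Gamma\max\{p_a,p_b\}+o(1)$.
- We have $-Cp_a-o(1)\le y_a\le Cp_b+o(1)$, and symmetrically for $y_b$.
- Inequality (6) holds with an additional error $o(1)$.

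Take an $(\varepsilon_0/n)$-equilibrium of the market, scaled so that the largest price is $1$. Write $\varepsilon=\varepsilon_0/n$. The inflow of good $g$ is at most $\varepsilon p_gW_g$, and the inflows sum to at least $-\varepsilon\,p\cdot W$ by (1). Every inflow is thus at most $2\varepsilon\|W\|_1=O(\varepsilon_0)$ in absolute value. The three estimates therefore apply to every copy of $\Gamma$, with $o(1)$ tending to zero with $\varepsilon_0$, uniformly over instances. We choose $\varepsilon_0$ last.

Let $P$ be the largest price of a main good. Then $P\ge1/(2K_\Gamma)$, so all errors are $o(P)$. The balance of a main good $g\ne0$ gives
$$p_g\le(1+C)p_0+\eta\Delta CP+o(P),\qquad(1+C)p_g\ge p_0-\eta\Delta CP-o(P).$$
Put $K=2(1+C)$, and take $\tau$ so small that $\eta\Delta CK\le1/4$ and $\delta\le K^{-2}$. The first inequality gives $P\le Kp_0$. The second then gives $p_g\ge p_0/K$. Hence (6) applies to every copy of $\Gamma$.

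Rescale so that $p_0=1$. From here on, the constants in $O(\cdot)$ depend only on $h$, $C$, and $\Delta$. The balance of $g$ gives $h(p_g)=O(\eta+\delta)$. Since $h$ vanishes only at $1$, the quantity $X:=\max_g|p_g-1|$, taken over main goods, tends to zero with $\tau$, uniformly over instances.

Put $\xi_g=(p_g-1)/\tau$ and $R=X/\tau$. By the table, the balance of $g$ reads
$$h(p_g)=\eta\big[\tau\ell_g(\xi)+O(X^3+\tau X)\big]+O(\delta).$$
Dividing by $\kappa\tau^d$ yields
$$\xi_g^d\,(1+O(X))=\ell_g(\xi)+O(X^2R+X+\tau).$$
Since $|\ell_g(\xi)|\le2R+1$ and $d\ge3$, this equation at a good with $|\xi_g|=R$ shows that $R=O(1)$. Thus $X=O(\tau)$. We fix $\tau$ so small that
$$|\xi_g^d-\ell_g(\xi)|\le0.01\qquad\text{for every main good }g\ne0. \tag{11}$$

**Step 7: Decoding.** By (11), $R^d\le2R+1.01$, so $R\le1.7$. For every node $v$, it follows that $|\xi_v|^d\le1.71$, and hence $|\xi_v|\le1.2$. If $\ell_{v'}\ge0.6$, then (11) gives first $\xi_{v'}\ge0.8$ and then $\xi_v\ge0.8$. Symmetrically, $\ell_{v'}\le-0.6$ implies $\xi_v\le-0.8$.

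Assign to $v$ the value $1$ if $\xi_v\ge0.8$, the value $0$ if $\xi_v\le-0.8$, and $\bot$ otherwise.

For a NOR gate, the form is at least $0.6$ if both inputs are $0$. It is at most $-0.8+1.2-1=-0.6$ if some input is $1$.

For a PURIFY gate, both forms are at least $0.6$ if the input is $1$, and both are at most $-0.6$ if the input is $0$. In every case, either $2\xi_a+1\ge1$ or $2\xi_a-1\le-1$, so at least one output lies in $\{0,1\}$. Hence the assignment solves the Pure-Circuit instance. ∎

### 5.3. Proof of Theorem 3

For $-1\le\rho<1$, every limit of CES excess demands satisfies (3). The function $z=(1-p_2/p_1,\ 1-p_1/p_2,\ 0,\dots,0)$ does not, which proves the last statement.

Now let $\rho<-1$, so that $\alpha=\rho/(\rho-1)>1/2$. Let $\mathcal V$ be the space of $C^m$ fields on the $n$ goods, with locally uniform convergence of derivatives up to order $m$. The fields $p\circ Z(p)$ of CES markets form a convex cone in $\mathcal V$; we allow real parameters, which can afterwards be approximated by rationals. By the Hahn–Banach theorem, it suffices to show that a continuous linear functional $\mathcal L$ that is nonnegative on this cone is zero.

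For a set $S$ of goods, let $\mathcal V_S$ consist of the fields that depend only on $p_S$ and have zero inflow outside $S$. We prove that $\mathcal L$ vanishes on $\mathcal V_S$ by induction on $r=|S|$. For $r=1$, we have $\mathcal V_S=\{0\}$. Let $r\ge2$.

**Step 1: Removing smaller markets.** Fix $i\in S$ and $c\in\mathbb R_{++}^{S\setminus i}$, and put $t_l=c_l(p_l/p_i)^\alpha$ for $l\in S\setminus i$. A CES trader who owns one unit of $i$ and uses the goods in $S$ has, for suitable coefficients, the field $p_i\Phi(t)$, where
$$\Phi_l(t)=\frac{t_l}{1+\sum_jt_j}\quad(l\ne i),\qquad\Phi_i(t)=\frac1{1+\sum_jt_j}-1.$$
For $T\subseteq S\setminus i$, let $t_T$ agree with $t$ on $T$ and vanish elsewhere. Define
$$\Psi(t)=\sum_{T\subseteq S\setminus i}(-1)^{r-1-|T|}\Phi(t_T),\qquad Y^{i,c}(p)=p_i\Psi(t).$$
Every term except $p_i\Phi(t)$ involves fewer than $r$ goods. By the induction hypothesis, $\mathcal L(Y^{i,c})\ge0$.

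Each derivative of $\Phi$ with respect to $\log t$ is a polynomial of degree at most $k$ divided by $(1+\sum_jt_j)^k$, for some $k$. Such a function has bounded partial derivatives of every order on the nonnegative orthant. Since $\Psi$ is the mixed difference of $\Phi$ in all variables, $\Psi$ and each of its derivatives with respect to $\log t$ are $O(\prod_l\min\{t_l,1\})$.

**Step 2: A mixture that cancels.** Let $\theta\in(0,\alpha)^S$ satisfy $\sum_l\theta_l=1$. By the preceding bound, the following integral converges in $\mathcal V$. Substituting $t$ for $c$ gives
$$\int Y^{i,c}\prod_{l\ne i}c_l^{-1-\theta_l/\alpha}\,dc=\Big(\prod_{l\in S}p_l^{\theta_l}\Big)v^i(\theta),\qquad v^i(\theta):=\int\Psi(t)\prod_{l\ne i}t_l^{-1-\theta_l/\alpha}\,dt. \tag{12}$$
The point $\bar\theta=(1/r,\dots,1/r)$ is admissible because $\alpha>1/2\ge1/r$. This is where the threshold enters: for $r=2$, the monomial in (12) is the square root of the product of the two prices.

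The full mixed derivative of $1/(1+\sum_jt_j)$ has a constant nonzero sign. So does $\Psi_i$, and hence $v^i_i(\bar\theta)\ne0$. The other coordinates of $v^i(\bar\theta)$ are equal, and all coordinates sum to zero. Thus $v^i(\bar\theta)=a(\mathbf 1_S-re_i)$, where $e_i$ is the $i$th unit vector and $a\ne0$ does not depend on $i$. In particular, $\sum_{i\in S}v^i(\bar\theta)=0$.

Sum (12) over $i$ at $\theta=\bar\theta$ and apply $\mathcal L$. The integrands are continuous and nonnegative, and their integrals sum to zero. Therefore $\mathcal L(Y^{i,c})=0$ for all $i$ and $c$.

**Step 3: Density.** For $\theta$ near $\bar\theta$, the vectors $v^i(\theta)$ span the vectors in $\mathbb R^S$ with zero sum. By (12), $\mathcal L$ annihilates $(\prod_lp_l^{\theta_l})v$ for every such $\theta$ and every zero-sum $v$.

Fix $v$ and $i\in S$. The map
$$f\mapsto\mathcal L\Big(p_i\,f\big((\log(p_l/p_i))_{l\in S\setminus i}\big)\,v\Big)$$
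is a compactly supported distribution on $\mathbb R^{r-1}$. Its Laplace transform is entire and vanishes on a nonempty open subset of $\mathbb R^{r-1}$, so the distribution is zero. Every element of $\mathcal V_S$ is a finite sum of fields of this form with $f\in C^m$. Hence $\mathcal L$ vanishes on $\mathcal V_S$, which completes the induction. ∎

## 6. Conclusion

We have determined which families of utility functions lead to tractable exchange markets in the model of Chen et al. (2017). Provided that individual demand can be computed efficiently, monotonicity in square-root prices is sufficient. Any failure of it makes the family PPAD-hard without help from linear traders. For CES utilities, the same threshold separates monotone excess demand from excess demand that is arbitrary up to approximation.

Several questions remain. Our reduction retains the model's assumption that a trader may want a single good, and we do not know whether it can be dropped. Our hardness holds for accuracy of order $1/n$, which leaves open the case of constant accuracy. It would also be interesting to locate the corresponding boundary for Fisher markets and for economies with production.
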